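\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\wt}{\widetilde}

\title{Euler classes of pseudo-Anosov flows and taut foliations in finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Euler class of a pseudo-Anosov flow or a taut foliation on a closed hyperbolic 3-manifold has dual Thurston norm at most one. We prove a converse in finite covers. Every rational class of dual norm less than one pulls back, in some finite cover, to the Euler class of a smooth taut foliation and of a quasigeodesic flow transverse to it. By a theorem of Frankel and Landry, it is then the Euler class of a pseudo-Anosov flow. The covers are built by gluing together pieces of different fibrations.
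\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the realization problem for flows and foliations on 3-manifolds, which goes back to Thurston \cite{Th}. The corresponding uniqueness problem for flows is now well understood. Two transitive Anosov flows whose periodic orbits represent the same free homotopy classes differ by flips in Seifert pieces \cite{BFeM}. On a hyperbolic manifold these classes determine a pseudo-Anosov flow \cite{BFrM}, and there are only finitely many such flows \cite{GL}. These results do not say which data occur.

The coarsest datum is the homology class of the singular orbits. If these orbits $\gamma$ have $p_\gamma$ prongs, then $\sum(1-p_\gamma/2)[\gamma]$ is Poincar\'e dual to the rational Euler class $e$ of the normal bundle of the flow. Let $\|\cdot\|^*$ be the dual Thurston norm on $H^2(M;\Q)$. Then $\|e\|^*\le1$, both for pseudo-Anosov flows \cite{Mo} and for taut foliations \cite{Th}. We show that, inside the unit ball, no other restriction survives in finite covers.

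\begin{theorem}[Realizing Euler classes]\label{thm:main}
Let $M$ be a closed oriented hyperbolic 3-manifold, and let $w\in H^2(M;\Q)$ satisfy $\|w\|^*<1$. Then some finite cover $p\colon M'\to M$ carries a smooth cooriented taut foliation with Euler class $p^*w$. The foliation is transversely affine, and it is transverse to a volume-preserving quasigeodesic flow.
\end{theorem}

\begin{corollary}\label{cor:pA}
The same cover carries a quasigeodesic pseudo-Anosov flow with Euler class $p^*w$.
\end{corollary}

The corollary uses the main theorem of the preprint \cite{FL}, which is not needed for Theorem~\ref{thm:main}. One step of the proof may be of separate interest.

\begin{theorem}[Null-homologous virtual fibers]\label{thm:null}
Every closed oriented hyperbolic 3-manifold $M$ has a connected finite cover that fibers over the circle, with a fiber that projects to zero in $H_2(M;\Q)$.
\end{theorem}

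\subsection{Earlier work and the boundary of the ball}
Thurston conjectured that every integral class of dual norm one satisfying a parity condition is the Euler class of a taut foliation. Gabai proved this for the vertices of the ball, see \cite{GY}. Yazdi disproved the conjecture \cite{Ya,GY}, and asked in \cite[\S9]{Ya} which points of the ball are realized, in $M$ or in a finite cover. The closest result to ours is due to Liu \cite{Liu}, who realizes rational classes of dual norm \emph{equal} to one in finite covers when certain Alexander polynomials are nonzero. At the center of the ball, Anosov flows with orientable foliations give taut foliations with zero Euler class; see \cite{BBMY} for many fibered examples.

Theorem~\ref{thm:main} answers the virtual question for every interior point and every closed hyperbolic manifold. We do not settle it for classes of dual norm exactly one.

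\subsection*{Outline}
In a finite cover, $w$ is a convex combination of Euler classes of fibrations. We build a further cover that follows each fibration on the right proportion of its volume. Section~\ref{sec:tools} collects tools. Section~\ref{sec:fiber} produces a surface $W$ along which to cut. Section~\ref{sec:walls} constructs \emph{walls}, which pass from one fibration to another. Like the flips of \cite{BFeM}, walls change the direction of a flow on part of the manifold. Section~\ref{sec:glue} studies the linear equations that govern regluing along $W$, and Section~\ref{sec:proofs} proves the theorems. The idea of building covers from gluing equations comes from Kahn--Markovic \cite{KM} and Agol \cite{Ag13}.

\section{Quasiconvex subgroups and finite covers}\label{sec:tools}

Throughout, $M$ is a closed oriented hyperbolic 3-manifold. Forms, classes and vector fields keep their names when pulled back. A closed form is \emph{rational} if its periods are. For $H<\pi_1M$ we write $Y_H=\HH/H$. An \emph{elevation} of a surface to a cover is a component of its preimage.

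\subsection{Consequences of virtual specialness}
We use the following results.
\begin{enumerate}
\item[(V1)] The group $\pi_1M$ is virtually compact special \cite{Ag13,Wi}. It virtually embeds in a right-angled Artin group, and its virtual first Betti number is infinite. Finitely generated subgroups are separable. Quasiconvex subgroups are virtual retracts \cite{HW}, and a product of two of them is separable \cite{Mi}.
\item[(V2)] There is a finite regular cover in which each top-dimensional cone of the Thurston norm of $M$ lies in the closure of a fibered cone \cite{Ag08,FKi}. Pull-back multiplies the norm by the degree \cite{Ga}. On a closed fibered cone the norm is minus the Euler class of the fibration \cite{Th}.
\item[(V3)] (Malnormal special quotient theorem \cite{Wi,AGM}.) Let $G$ be hyperbolic and virtually compact special, and let $\{P_j\}$ be a finite malnormal collection of quasiconvex subgroups. There are finite index subgroups $\dot P_j\lhd P_j$ with the following property. If $K_j\lhd P_j$ lies in $\dot P_j$ and $P_j/K_j$ is finite or virtually cyclic, then $G/\langle\!\langle\bigcup K_j\rangle\!\rangle$ is hyperbolic and virtually compact special, and each $P_j/K_j$ injects in it.
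\end{enumerate}

The lifts to $\HH$ of a closed embedded oriented surface $S$ are its \emph{sheets}. We call $S$ \emph{acylindrical} if it is quasi-Fuchsian and the stabilizers of distinct sheets intersect trivially. In that case, for each $r$, the $r$-neighborhoods of distinct sheets meet in sets of uniformly bounded diameter.

Some finite cover of $M$ contains a connected nonseparating acylindrical surface. Indeed, a cover with $b_1\ge2$ has a non-fibered class, and hence a nonseparating quasi-Fuchsian surface. Its group is separable, so it is malnormal in a subgroup of finite index \cite{HrW}.

Given a connected acylindrical surface $W$, a \emph{chamber} is a connected finite cover of a component of $M$ cut along $W$. A \emph{union of chambers} is obtained from finitely many chambers by gluing some pairs of boundary components that lie over opposite sides of $W$, using isomorphisms of covers of $W$. A union of chambers without boundary is a finite cover of $M$.

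\begin{lemma}\label{lem:msqt}
Let $X$ be a connected union of chambers with nonempty boundary, and let $F_1,\dots,F_k$ be distinct elevations of $W$ to $X$.
\begin{enumerate}
\item[(i)] For every sufficiently deep finite regular cover $W_*\to W$, there is a finite cover of $X$ in which all elevations of the $F_j$ are isomorphic to $W_*$.
\item[(ii)] Let $z$ be a rational closed form defined near $F_1$. Some finite cover of $X$ carries a rational closed form that vanishes near the elevations of $F_2,\dots,F_k$ and equals $c_bz$ near each elevation $b$ of $F_1$, where $c_b\in\Q$ and $c_b=1$ for at least one $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\pi_1X$ is a quasiconvex subgroup of $\pi_1M$, and the groups $P_j=\pi_1F_j$ form a malnormal collection in it. For (i), apply (V3) with $K_j=\pi_1W_*$, and use residual finiteness of the quotient.

In (ii) we may assume that $z$ is not exact. Take $K_1=\dot P_1\cap\ker[z]$ and $K_j=\dot P_j$ for $j>1$. The quotient virtually retracts onto an infinite cyclic subgroup of $P_1/K_1$. This gives a class on a finite cover of $X$ that restricts to a multiple of $[z]$ on each elevation of $F_1$, not always zero, and to zero on the other elevations. Rescale it and choose a suitable representative.
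\end{proof}

\subsection{Isolating blocks}
All sutured manifolds have annular sutures. A nonsingular vector field is \emph{adapted} to a sutured manifold if it enters along $R_-$, exits along $R_+$, and is tangent to the sutures, crossing them from $R_-$ to $R_+$. The next lemma is a form of the construction of Conley and Easton, see \cite{Co}.

\begin{lemma}\label{lem:block}
Let $\phi$ be a vector field on $M$ on which some closed form is positive, and let $H$ be quasiconvex of infinite index. Every compact subset of $Y_H$ lies in a compact sutured manifold $T$ such that $\phi$ is adapted to $T$ and $Y_H$ is obtained from $T$ by adding a collar.

Moreover, if $h_\infty\colon Y_H\to\R$ satisfies $dh_\infty(\phi)\ge c>0$ outside a compact set, then there is a smooth function $h$ that vanishes on $T$, satisfies $dh(\phi)>0$ off $T$, and equals $h_\infty$ outside a compact set.
\end{lemma}

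\begin{proof}
Orbits lift to uniform quasigeodesics. So the distance to the convex core is convex along orbits, up to a uniform error and reparameterization. It follows that the set of points escaping to infinity in positive time is open, and that the flow acts properly on it. Its orbit space is a surface $O_+$, in which the orbits meeting a given compact set form a relatively compact subset. Define $O_-$ in the same way for negative time.

The orbits that stay far from the core form a common neighborhood of infinity in $O_+$ and $O_-$. Choose a closed subsurface $E$ of this neighborhood whose complements in $O_\pm$ have compact closures $R_\pm$. Choose a section of the flow over $R_-$ far in the past and a section over $R_+$ far in the future. Remove from $Y_H$ the orbits in the interior of $E$, the points before the first section, and the points after the second. What remains is a compact sutured manifold $T$. Since $H_*(E,\partial E)\cong H_*(Y_H,T)$ is finitely generated, we may shrink $E$ to a union of half-open annuli. Then the complement of $T$ is a collar.

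To construct $h$, first integrate along orbits a function that is zero on $T$ and positive elsewhere, starting from $T$ or from a section over $E$. This gives a function with the first two properties. On half-orbits that escape, $h_\infty$ tends to $\pm\infty$. So on any compact family of orbits we may modify our function, keeping it increasing, to equal $h_\infty$ at large times. On orbits far out in $E$, the function $h_\infty$ is increasing everywhere. We pass to it using a partition of unity on $E$.
\end{proof}

\subsection{Extending closed forms with small norm}
A class in $H^1(H;\Q)$ is \emph{carried by} $S$ if it is the signed count of crossings with the sheets of $S$, for some $H$-invariant rational weights on the sheets. A form on $Y_H$ \emph{decays} if its norm decreases exponentially with the distance to the convex core. If $H$ is quasiconvex of infinite index, every class has a decaying representative, obtained by pulling back along the nearest point projection to a neighborhood of the core.

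\begin{lemma}\label{lem:small}
Let $S$ be acylindrical and let $H$ be quasiconvex of infinite index. Let $\eta_1,\dots,\eta_k$ be decaying closed forms on $Y_H$ whose classes are carried by $S$. Suppose that $|\eta_j|<\varepsilon$ outside the interior of a compact set $C$. Then there is a finite cover $N$ of $M$ with $H<\pi_1N$ such that $C$ embeds in $N$ and each $\eta_j|_C$ extends to a closed form on $N$ of norm less than $3\varepsilon$ outside $C$. The classes of these extensions are rational combinations of elevations of $S$. One may take $\pi_1N$ inside any given finite index subgroup containing $H$.
\end{lemma}

\begin{proof}
The first step is a combination argument in the style of Gitik \cite{Gi}. We work inside the given finite index subgroup. Let $Z\subset\HH$ be a convex $H$-cocompact set containing the preimage of $C$. The sheets meeting $Z$ fall into finitely many $H$-orbits. Fix a large $D$. For each such sheet $\Sigma$, the elements $g\in\operatorname{Stab}\Sigma$ with $d(Z,gZ)<D$ fall into finitely many double cosets of $H\cap\operatorname{Stab}\Sigma$. By separability there is a finite index subgroup $P_\Sigma<\operatorname{Stab}\Sigma$ containing $H\cap\operatorname{Stab}\Sigma$ with $d(Z,gZ)\ge D$ for all $g\in P_\Sigma\smallsetminus H$. Choose these subgroups $H$-equivariantly, and amalgamate $H$ with one $P_\Sigma$ from each orbit. The vertices of the Bass--Serre tree are labelled alternately by translates of $Z$ and by sheets.

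Given a reduced path in this tree, join consecutive translates of $Z$ by shortest segments, and connect these segments by geodesics inside the translates. Each shortest segment has length at least $D$, leaves the convex sets orthogonally, and stays close to the corresponding sheet. Consecutive segments follow different sheets, so their overlap is bounded independently of $D$. For large $D$ the broken path is therefore a uniform quasigeodesic. The same holds if the path starts or ends at a point of a sheet.

Consequently the amalgam embeds as a subgroup $H^+$. Moreover, for any given $L$ and for $D$ large, the labels of distinct vertices are more than $L$ apart unless the vertices are adjacent or are two sheets with a common neighbor. The union of all labels is $H^+$-cocompact. By separability of $H^+$, choose $\pi_1N>H^+$ so that every element of $\pi_1N\smallsetminus H^+$ moves this union more than $L$ away from itself. Call the $\pi_1N$-translates of the labels \emph{special}.

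Fix $\eta=\eta_j$. Extend its weights from the sheets meeting $Z$ to all special sheets, equivariantly. Let $f$ be the weighted count of special sheets crossed from a base point. Let $f_Z$ count only the sheets meeting $Z$. Any such sheet that separates a point from its projection to $Z$ passes near that projection, so the number of these sheets is bounded. Since $\eta$ decays, $f_Z$ is within some constant $C_0$ of a primitive of $\eta$, where $C_0$ is independent of $L$. For large $L$, the set $C$ embeds in $N$, and on its preimage $\wt C\subset\HH$ there is a primitive $F$ of $\eta$ such that $F-f$ is $\pi_1N$-invariant and $|F-f|\le C_0$.

Consider a path of length $\ell$ that joins two points of $\wt C$ and avoids its interior. Set $R=6C_0/\varepsilon$ and take $L>R$. If $\ell\le R$, both ends belong to the same translate of $Z$, and $F$ changes by at most $\varepsilon\ell$. Otherwise cut the path into at most $2\ell/R$ arcs of length at most $R$. The special sheets meeting one arc all meet a single special translate of $Z$. So along an arc of length $\ell'$, the function $f$ changes by at most $\varepsilon\ell'+2C_0$. In total, $F$ changes by at most $\varepsilon\ell+6C_0\ell/R=2\varepsilon\ell$.

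Let $d'$ be the path metric of the complement of the interior of $\wt C$. The formula $F(x)=\inf_{y\in\partial\wt C}\bigl(F(y)+2\varepsilon d'(x,y)\bigr)$ now extends $F$ equivariantly, with local Lipschitz constant $2\varepsilon$ outside $\wt C$. Smooth the extension and take its differential. To leave room for the smoothing, run the argument with a slightly larger $C$.
\end{proof}

\section{Acylindrical homology fibers}\label{sec:fiber}

\begin{definition}
A connected nonseparating surface $W\subset M$ is a \emph{homology fiber} if both inclusions of $W$ into $M$ cut along $W$ are isomorphisms on integral homology.
\end{definition}

\begin{proposition}\label{prop:fiber}
Suppose that $M$ contains a connected nonseparating acylindrical surface $S$.
\begin{enumerate}
\item[(i)] If finitely many classes in $H^2(M;\Q)$ all vanish on one fiber of $M$, then they all vanish on an acylindrical homology fiber in some finite cover.
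\item[(ii)] For every rational fibered class $v$, some finite cover contains an acylindrical surface whose dual class restricts to a fixed positive multiple of $v$ on every elevation of $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
We perturb a fibration so that its fiber misses exactly one horseshoe. Let $v_1,\dots,v_k$ be rational classes in one fibered cone. Let $\phi$ be a smooth model \cite{GK} of the pseudo-Anosov suspension flow of that cone. Represent each $v_j$ by a form that is positive on $\phi$ \cite{Fr}. Let $\mathcal O$ be the orbit space of the lifted flow.

\smallskip\emph{Step 1: a horseshoe.}
Closed orbits span $H_1(M;\Q)$, so some lifted orbit has its endpoints on opposite sides of a sheet of $S$. This is an open condition. Choose a small product rectangle in $\mathcal O$ on which it holds, and two regular periodic points in its interior. Let $g_1,g_2$ be high powers of the corresponding deck transformations, translating in the direction of the flow and preserving half-leaves. They act on the tree dual to $S$ as hyperbolic elements whose axes have distinct ends. So $H=\langle g_1,g_2\rangle$ is a Schottky group acting freely on this tree, and every class on $H$ is carried by $S$.

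A bounded orbit in $Y_H$ follows a reduced bi-infinite word in $g_1,g_2$. The word is positive, because $v_1$ increases along orbits. The $g_i$ stretch the rectangle across itself, so every positive word is followed by an orbit, and this orbit is unique by expansivity. Thus the set $\Lambda$ of bounded orbits is the suspension of a horseshoe with two orientation-preserving branches. Its Conley index \cite{Co} is the reduced mapping torus of a circle map of degree two. This has trivial integral homology, since $1-2$ is a unit.

\smallskip\emph{Step 2: a homology fiber.}
Let $T\supset\Lambda$ be given by Lemma~\ref{lem:block}. Choose $h_\infty$ so that $dh_\infty-v_j$ decays, and let $h_j$ be the function given by that lemma. Apply Lemma~\ref{lem:small} to the forms $dh_j-v_j$. We obtain a cover $N\supset T$ and closed forms $a_j=v_j+\eta_j$ that vanish on $T$ and are positive on $\phi$ elsewhere. The average of $|\eta_j|$ over $N$ can be made as small as we like.

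Let $u$ be the primitive integral class that is a positive multiple of a given rational convex combination of the $a_j$. The corresponding form defines a map $N\to\R/\Z$ sending $T$ to $0$. Let $W$ be the preimage of $1/2$. It is transverse to $\phi$, and $N$ cut along $W$ is an isolating block with invariant set $\Lambda$. By invariance of the Conley index, each of its components is a homology product. These components form a cycle and $u$ is primitive, so there is only one. Hence $W$ is a homology fiber.

Since $W$ is transverse to $\phi$, it minimizes the Thurston norm and $u$ lies in the closed fibered cone. The class $u$ vanishes on a closed orbit, so it lies on the boundary of the cone and is not fibered \cite{Fr,Th}. Therefore $W$ is quasi-Fuchsian, by the theorem of Bonahon and Thurston.

\smallskip\emph{Step 3: acylindricity.}
Pass to the cyclic cover of large degree $m$ defined by $u$, and keep a single lift of $W$. It is still a homology fiber. Suppose that $g\ne1$ stabilizes two sheets. Then it stabilizes two sheets $P,P'$ bounding the same complementary region. Both are within a distance independent of $m$ from the axis of $g$. So for large $m$ the flow leaves the region through both sheets or enters through both. By symmetry, assume that it leaves.

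The orbits meeting the half-spaces beyond $P$ and beyond $P'$ form two disjoint subsets of $\mathcal O$. They are open, connected, $g$-invariant, and saturated by stable leaves. They therefore project to disjoint $g$-invariant subtrees of the stable leaf space, and $g$ fixes both ends of the bridge between these subtrees. Each $g$-invariant leaf contains an orbit fixed by $g$, and in a suspension flow there is at most one such orbit $o$. So the bridge is the single leaf through $o$.

Since $u(g)=0$, the orbit $o$ lies in a lift of $\Lambda$, and in particular it is regular. It follows that the other orbits near $o$ in its unstable leaf all pass beyond $P$ or $P'$, while $o$ does not. But some of these orbits belong to the same lift of $T$ as $o$, and that lift crosses no sheet. This contradiction shows that $W$ is acylindrical.

\smallskip
For (i), we may assume that the given classes are independent, so that they define a surjection $H^1(M;\Q)\to\Q^r$. Choose the $v_j$ so that $0$ is interior to the convex hull of their images. The same is then true for the $a_j$, and we choose the convex combination that maps to $0$. For (ii), take $k=1$. The class of $\eta_1$ is a combination of elevations of $S$, so it vanishes on each of them.
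\end{proof}

\section{Walls between fibrations}\label{sec:walls}

In this section and the next we assume that $\pi_1M$ embeds in a right-angled Artin group, that $W\subset M$ is an acylindrical homology fiber, and that $w\in H^2(M;\Q)$ vanishes on $W$. Let $A$ be $M$ cut along $W$, and let $M_\infty$ be the infinite cyclic cover dual to $W$. Let $A_n\subset M_\infty$ be the union of $n$ consecutive copies of $A$. Both $M_\infty$ and $A_n$ have the homology of $W$. We call the negative side of $W$ its left side.

\subsection{States and pieces}
\begin{definition}
A \emph{state} is a pair $(v,\phi)$, where $v$ is a rational closed form on $M$ and $\phi$ is a divergence-free vector field with $v(\phi)>0$. We require that both the Euler class and the flux of $\phi$ vanish on $W$.
\end{definition}

Every rational fibered class whose Euler class vanishes on $W$ underlies a state. Indeed, a fibration has a divergence-free transverse field. Neither of the classes $\pm[W]$ lies in the closed fibered cone, so there are positive closed transversals meeting $W$ with either sign \cite{Fr}. Adding fields supported near these transversals makes the flux zero.

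For a nonsingular field $\psi$, let $\Omega_\psi$ be the Euler form of the oriented bundle $\psi^\perp$, with the connection induced by the hyperbolic metric. Note that $\Omega_{-\psi}=-\Omega_\psi$. Represent $w$ by a rational multiple $\omega$ of the Chern form of a line bundle with connection. Then a multiple of $\Omega_\psi-\omega$ is also the Chern form of a line bundle with connection. By a \emph{primitive} of $\Omega_\psi-\omega$ we mean one that comes from a trivialization of a power of this bundle, up to a rational closed form. Primitives exist on a compact manifold whenever $\Omega_\psi-\omega$ is exact, and any two differ by a rational closed form.

\begin{definition}
A \emph{piece} is a union of chambers with nonempty boundary, equipped with a divergence-free field $\psi$, a rational closed form $\alpha$ with $\alpha(\psi)>0$, and a primitive $\beta$ of $\Omega_\psi-\omega$. Near each boundary component, $\psi$ must be the field of a state.
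\end{definition}

For example, each state makes $A_n$ into a piece, which we call \emph{plain}.

Fix a sheet $\wt W$. Let $\cG$ be the $\Q$-vector space of germs along $\wt W$ of closed forms that descend to rational forms on some finite cover of $W$. A rational closed form near an elevation of $W$ of degree $d$ determines $d$ germs in $\cG$, counted with multiplicity, and $\pi_1W$ permutes them. A germ is \emph{closable} for the state $(v,\phi)$ if it arises in this way from a rational closed form that is positive on $\phi$ on some finite cover of $M$.

\begin{proposition}[Existence of walls]\label{prop:wall}
Let $(v,\phi)$ and $(v',\phi')$ be states. For all large $n$, and for every $x_0\in H^1(A_n;\Q)$, there is a union of chambers $X=X_L\cup X_0\cup X_R$ with the following properties. The part $X_0$ is a finite cover of $A_n$, whose left and right boundaries are glued to $X_L$ and $X_R$. The manifold $X$ carries a divergence-free field $\psi$ and rational closed forms $a,x$ such that:
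\begin{enumerate}
\item[(a)] $(a+\delta x)(\psi)>0$ for all small $\delta>0$, and $\Omega_\psi-\omega$ is exact;
\item[(b)] near $\partial X\cap X_L$ we have $\psi=\phi$ and the germs of $a$ are closable for $(v,\phi)$, and likewise on the right for $(v',\phi')$;
\item[(c)] $a=0$ on $X_0$, and the transfer of $[x|_{X_0}]$ to $A_n$, divided by the degree, is as close to $x_0$ as we wish;
\item[(d)] every class on $X_0$ pulled back from $A_n$ extends over $X$.
\end{enumerate}
\end{proposition}

The rest of this section proves the proposition.

\subsection{A taut sutured manifold}
Let $Y=Y_{\pi_1A_n}$. It is the union of $A_n$ and two product ends. Lemma~\ref{lem:block} gives sutured manifolds $T_\phi$ and $T_{\phi'}$ containing $A_n$, each diffeomorphic to it. Let $T\subset Y$ be the sutured manifold that has the left boundary of $T_\phi$ and the right boundary of $T_{\phi'}$.

\begin{lemma}\label{lem:taut}
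For large $n$, the sutured manifold $T$ is taut.
\end{lemma}

\begin{proof}
We first show that $T_\phi$ is taut. Scale $v$ to be integral and use it to twist the coefficients $\Q(t)$. Flowing backward for a long time, and stopping on $R_-$, gives a self-map of $(T_\phi,R_-)$ homotopic to the identity. In the cover defined by $v$, it lowers by a large amount every point that it does not send to $R_-$. So the identity of the relative chain complex is homotopic to a map $f$ whose matrix entries involve only negative powers of $t$. Then $1-f$ is both invertible and null-homotopic, and $H_*(T_\phi,R_-;\Q(t))=0$. The same holds for $R_+$. Specialize $t$ to a transcendental number of modulus one. An irreducible balanced sutured manifold, other than a ball or a solid torus, is taut if $H_1(T_\phi,R_-)$ vanishes with some unitary coefficients \cite{FKim}. So $T_\phi$ is taut.

Write $R_\pm^L$ and $R_\pm^R$ for the left and right parts of $R_\pm$, and put $\kappa=|\chi(W)|$. These four surfaces have no disk components. Each has Euler characteristic $-\kappa/2$, because the Euler class of $\phi$ vanishes on $W$. The Thurston norm of $[R_-]+m[W]$, relative to the sutures, is a convex function of $m$. It equals $\kappa$ at $m=0$. It is at most $\kappa$ at $m=\pm1$, where the class is represented by $R_+^L\cup R_-^R$ and $R_-^L\cup R_+^R$. Hence it is at least $\kappa$ for all $m$. Adding a copy of $R_-^R$, we see that a surface in a class $[R_-^L]+m[W]$ that avoids the right boundary has complexity at least $\kappa/2$. The analogous statement holds on the right of $T_{\phi'}$.

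Now let $\Sigma\subset T$ be an incompressible norm-minimizing surface in the class of $R_-(T)$, with boundary in the sutures. Its complexity is at most $\kappa$. We claim that no component meets both the left and the right boundary. An annulus is excluded by acylindricity. Any other component can be pleated in $Y$ with geodesic boundary. It then has area at most $2\pi\kappa$ and systole at least that of $M$, so its left and right boundaries are a bounded distance apart. These boundaries lie in the convex cores of the two ends of $A_n$, and the distance between these cores tends to infinity with $n$. This proves the claim.

Thus $\Sigma$ is the disjoint union of a surface avoiding the right boundary and a surface avoiding the left boundary. Since $H_2(T)=\Z[W]$, the bound above applies to each. So $\Sigma$ has complexity at least $\kappa$, which is the complexity of $R_\pm(T)$.
\end{proof}

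\subsection{Fibering in a cover of degree a power of two}
We now run Agol's argument \cite{Ag08}, in the sutured form of \cite{FKi}, keeping track of the cover and of the class.

\begin{lemma}\label{lem:rfrs}
There is a regular cover $T'\to T$ of degree a power of two, with an adapted vector field, such that classes arbitrarily close to $x_0$ are represented by rational closed forms that are positive on this field.
\end{lemma}

\begin{proof}
By \cite{KS}, subgroups of right-angled Artin groups are RFR$p$ for every prime $p$. So there is a tower of regular covers $T_i\to T$ of degrees powers of two, with $\bigcap\pi_1T_i=1$, in which $\pi_1T_{i+1}$ contains the kernel of $\pi_1T_i\to H_1(T_i;\Q)$.

The \emph{guts} of a taut sutured manifold are the non-product components that remain after cutting along product disks and annuli. They are taut and $\pi_1$-injective, and have nontrivial fundamental group. We use the following fact \cite[\S\S3--4]{Ga}, \cite{Sc}, \cite[\S3]{FKi}. There is a complexity with values in a well-ordered set such that, for a component $G$ of the guts and a nonzero class in $H^1(G;\Z)$, some taut decomposition of $G$ along a surface dual to that class leaves guts whose components all have smaller complexity.

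Decompose $T$ along a multiple of $x_0$, if $x_0\ne0$, and take the guts. Pass to the last $T_i$ to which all components of the guts lift. Some component then has nonzero image in $H_1(T_i;\Q)$, and so do all of its lifts. Choose $x_1\in H^1(T_i;\Z)$ that is nonzero on these lifts. Decompose every component on which $x_1$ is nonzero, take guts, and repeat. Count all lifts of a component once, and always choose the next class generically, so that they are decomposed at the same step. Then each step replaces at least one complexity by finitely many smaller ones. So the process ends, in some $T'=T_i$, with empty guts and with classes $x_0,\dots,x_r$.

Reassemble $T'$ from the product pieces with their vertical fields. We obtain an adapted field that is positively transverse to the decomposing surfaces. Let $\Lambda_j$ be the set of complete orbits that miss the surfaces used for $x_0,\dots,x_{j-1}$, so that $\Lambda_{r+1}=\emptyset$. The class $x_j$ is nonnegative on invariant probability measures in $\Lambda_j$, and vanishes only on those supported in $\Lambda_{j+1}$. By compactness and descending induction, $x_0+\epsilon_1(x_1+\epsilon_2(x_2+\cdots))$ is positive on all invariant probability measures for suitable small $\epsilon_j>0$, with $\epsilon_1$ as small as we like. By the Hahn--Banach argument of \cite{Su}, it is represented by a form positive on the field.
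\end{proof}

The group ring over $\mathbb F_2$ of a finite $2$-group is filtered by trivial modules. Hence $T'$ is a homology product over $\mathbb F_2$, and therefore over $\Q$. This is the reason for using these covers: they create no new closed surfaces on which the Euler class could be nonzero.

\subsection{Proof of Proposition~\ref{prop:wall}}
Fix a smooth $\pi_1W$-equivariant map $r$ from $\HH$ to a thin collar of $\wt W$ that is the identity near $\wt W$ and whose derivative decays exponentially. The form $v-r^*v$ is exact on $Y_{\pi_1W}$. The ends of $Y$ are ends of $Y_{\pi_1W}$. So Lemma~\ref{lem:block} gives a function $h$ on $Y$ that vanishes on $T$ and is strictly increasing along $\phi$ to the left of $T$ and along $\phi'$ to the right. Outside a compact set, $dh$ equals $v-r^*v$ on the left and $v'-r^*v'$ on the right.

\smallskip\emph{The field.}
Let $Y'\supset T'$ be the cover given by Lemma~\ref{lem:rfrs}. After an isotopy, the adapted field on $T'$ extends by $\phi$ and $\phi'$ to a field $\psi_0$ on $Y'$. Extend the positive form on $T'$, whose class we may take to be nonzero, to a bounded closed form on $Y'$. Adding a large multiple of $dh$ gives a closed form $x$ with $x(\psi_0)\ge c>0$.

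A primitive of $x$ on $\HH$ is then a trivial fibration over $\R$, so its level sets are connected. As $[x]\ne0$, every point of $Y'$ lies on a closed curve on which $x$ is positive. The divergence of $\psi_0$ has compact support, and its integral is zero by the flux condition on states. Cancel it with a compactly supported field. Then restore positivity of $x$ by adding divergence-free fields supported near finitely many positive closed curves. We obtain a divergence-free field $\psi$ with $x(\psi)>0$, equal to $\psi_0$ outside a compact set. Enlarge $T$ so that $T'$ contains this set, and choose $h$ again. Now $(dh+\delta x)(\psi)>0$ for all $\delta>0$. The form $\Omega_\psi-\omega$ has a primitive on $Y'$, since $H_2(Y';\Q)$ is generated by a surface far out in the left end.

\smallskip\emph{Replacing the ends.}
We treat the left end. Apply Proposition~\ref{prop:fiber}(ii) to $v$ with $S=W$, obtaining an acylindrical surface $S'$ in a cover $M_1$. Let $F$ be a common finite cover of an elevation of $W$ to $M_1$ and of the left boundary of the preimage $A_n'\subset Y'$ of $A_n$. For $H=\pi_1F$, the class of $-r^*v$ on $Y_H$ is carried by $S'$.

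Let $C\subset Y_H$ be a large product neighborhood of $F$. We choose it so that $|r^*v|<\varepsilon$ outside it, and so that its left half contains every point of the left end where $\psi\ne\phi$ or $dh\ne v-r^*v$. Lemma~\ref{lem:small} gives a cover $N\supset C$ and a closed form $a$ with $a=v-r^*v$ on $C$ and $|a-v|<3\varepsilon$ elsewhere. For small $\varepsilon$ we have $a(\phi)>0$ outside $C$.

The preimage of $W$ cuts $Y_H$ into regions, and the dual graph is a tree. Only finitely many regions and surfaces meet the unit neighborhood $C^+$ of $C$. By (V1) we may assume that they have distinct images in $N$, and that $\pi_1N$ retracts onto $H$. Let $X_L$ consist of the chambers of $N$ that meet the left half of $C^+$, glued along those elevations of $W$, other than $F$, that meet it. Then $F$ is a boundary component of $X_L$, the left half of $C$ is a collar of $F$, and the other boundary components miss $C^+$. On this collar replace $\phi$ by $\psi$ and $a$ by $dh$.

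The retraction onto $H$ extends any closed form on the collar over $X_L$. In particular it extends $x$, and it gives (d). Since $X_L$ is a tree of chambers, it lifts to $M_\infty$, so $\Omega_\phi-\omega$ has a primitive on it. On the outer part of the collar, this primitive differs from the one on $Y'$ by a closed form. Extending that form over $X_L$, we make the two primitives agree.

Let $F_1\ne F$ be a boundary component of $X_L$. The class of $a-v$ on $F_1$ is carried by $S'$, and the form $r^*(a-v)$ on $Y_{\pi_1F_1}$ has norm $O(\varepsilon)$, with a constant depending only on $r$. Lemma~\ref{lem:small} extends it from a neighborhood of $F_1$ to a form of norm $O(\varepsilon)$ on a finite cover of $M$. So for small $\varepsilon$ the germs of $a$ along $F_1$ are closable.

Construct $X_R$ in the same way. By Lemma~\ref{lem:msqt}(i), there are finite covers of $X_L$, $A'_n$ and $X_R$ whose boundary components are all isomorphic. Glue suitable numbers of copies of them along the preimages of $\partial A_n'$. This gives $X$, and (a)--(d) hold by construction.\qed

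\section{Building covers by gluing}\label{sec:glue}

\subsection{The gluing equations}
Fix finitely many states $(v_i,\phi_i)$, with Euler classes $e_i$, and primitives $b_i$ of $\Omega_{\phi_i}-\omega$ near $W$. Each boundary component of a piece is assigned one of these states. If it has degree $d$ over $W$, it determines $d$ \emph{labels} $(i,z,y)$, where $z\in\cG$ is a germ of $\alpha$ and $y\in\cG$ is the corresponding germ of $\beta-b_i$. Count the labels positively if the piece lies to the left of the component, and negatively otherwise. The result is a finitely supported signed measure $\partial X$, invariant under $\pi_1W$. Its total mass is zero, and passing to a cover multiplies it by the degree. A \emph{collection} is a finite combination of pieces with positive rational weights.

\begin{lemma}\label{lem:glue}
If a collection has $\partial=0$, then finite covers of its pieces, in the given proportions, can be glued to a possibly disconnected finite cover of $M$ on which $\psi$, $\alpha$ and $\beta$ are globally defined. If $\partial$ vanishes only after forgetting $y$, the same holds for $\psi$ and $\alpha$.
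\end{lemma}

\begin{proof}
By Lemma~\ref{lem:msqt}(i) we may assume that every boundary component is the same regular cover $W_*$. Clear denominators. For each orbit of labels there are then equally many boundary components of either sign. Pair them, and glue each pair by an isomorphism that matches the germs.
\end{proof}

Let $\cG_0\subset\cG$ be the space of $\pi_1W$-invariant germs, which are the germs along $W$ itself. Define the \emph{flux} $\Phi\colon\cG_0\to H^2(M;\Q)$ by $\Phi(z)(\xi)=\int_Wz\wedge\xi$ for $\xi\in H^1(M;\Q)$. By the Mayer--Vietoris sequence, $\ker\Phi$ consists of the differences between the right and left boundary germs of rational closed forms on $A$. In particular $\Phi$ is well defined on $H^1(A_n;\Q)$.

For an invariant measure $\mu$ on labels, let $\mu_i$ be its part in state $i$, and put $\bar z_i=\int z\,d\mu_i$ and $\bar y_i=\int y\,d\mu_i$. These means lie in $\cG_0$. Stokes' theorem gives two formulas.
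\begin{enumerate}
\item[(S1)] Give a wall from state $i$ to state $j$ the weight $1/\deg(X_0\to A_n)$. Its boundary has mass $-1$ in state $i$ and $+1$ in state $j$. A closed form on the wall whose normalized transfer to $A_n$ is $x$ contributes flux $-\Phi(x)$ to state $i$ and $\Phi(x)$ to state $j$.
\item[(S2)] If the boundary of a collection has mass zero in every state, then $\sum_i\Phi(\bar y_i)(\xi)$ is the weighted sum over the pieces of $\int(\Omega_\psi-\omega)\wedge\xi$.
\end{enumerate}

\subsection{Reduction to finitely many moments}
The next proposition reduces the gluing equations to finitely many linear conditions. We fix one state $(v,\phi)$ and omit it from the labels. We write $|\mu|$ for total variation.

\begin{proposition}\label{prop:moments}
Given finitely many closable germs, there is a finite subset of $\cG$ such that the following holds for every finite-dimensional $\pi_1W$-invariant subspace $\cZ\subset\cG$ containing it. There are a neighborhood $\cU\subset\cZ$ of $v$ and of the given germs, a constant $B$, and collections $\mathcal H_k$ for $k\ge1$, such that:
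\begin{enumerate}
\item[(i)] $\partial\mathcal H_k$ is supported in $\cU\times\cZ$, vanishes after forgetting $y$, and satisfies $|\partial\mathcal H_k|\le B$.
\item[(ii)] Let $\mu$ be a finitely supported invariant rational measure on $\cU\times\cZ$ that integrates $1$, $z$, $y$ and $z\otimes y$ to zero. If $k\ge B|\mu|$, then $\partial\mathcal H_k+\mu$ is the boundary of a collection.
\end{enumerate}
All pieces used have $\psi=\phi$, $|\alpha|\le B$ and $\alpha(\phi)\ge1/B$.
\end{proposition}

\begin{proof}
\emph{Step 1: the collections.}
Each given germ comes from a finite cover $N$ with a closed form $\alpha_1$ that is positive on $\phi$. The forms $\alpha_s=(1-s)v+s\alpha_1$, $0\le s\le1$, are also positive. Their germs along \emph{all} elevations of $W$ to these covers trace out a finite union $\Gamma$ of segments issuing from $v$. We require that $\cZ$ contain the endpoints of these segments, and that $\cZ\cap\cG_0$ surject onto $H^1(W;\Q)$. Pass to a further cover of each $N$, so that all germs in $\cZ$ are defined on every elevation.

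Fix $N$, an elevation $F\subset N$, and a rational $s$. Pull $N$ back to $A_{2k}$. Equip the result with $\phi$, with $\alpha_s$, and with a primitive pulled back from $A_{2k}$, chosen so that its $y$-germ at every level lies in $\cZ$. View the result as $k$ double layers, each with a copy of $F$ at its middle level. The boundary measure involves only the two end levels, and the $z$-labels there agree. We let $\mathcal H_k$ be the sum of these over a finite set of triples $(N,F,s)$, chosen below. This gives (i).

\smallskip\emph{Step 2: changing a double layer.}
Apply Lemma~\ref{lem:msqt}(ii) to $F$ and the boundary of a double layer, once for each element of a basis of $\cZ$. We obtain a finite cover of the double layer, an elevation $F'$ of $F$, and closed forms that depend linearly on $z\in\cZ$, equal $z$ near $F'$, and vanish near the boundary. By adding such forms to $\alpha$ and $\beta$, we can give $F'$ any label $q=(z,y)$, where $y$ is arbitrary and $z$ is close to the germ of $\alpha_s$. The allowed distance is uniform in $s$. We choose the finite set of triples so that the allowed germs cover a neighborhood of $\Gamma$.

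Cut along $F'$, and apply Lemma~\ref{lem:msqt}(ii) to one of its two sides and a germ in $\cZ$, with zero on all other boundary components. Add $t$ times the resulting form to $\alpha$, with $t$ small, or to $\beta$, with $t$ arbitrary. The labels at the two ends of the layer do not change. Up to a positive factor, the boundary measure changes by the $\pi_1W$-average of
\begin{equation}\label{eq:noise}
\pm\sum_b n_b^\pm\bigl(\delta_{q+c_b^\pm td}-\delta_q\bigr).
\end{equation}
Here the sign is determined by the side, $d$ is the chosen direction in one of the factors of $\cZ\times\cZ$, the $n_b^\pm$ are positive, and the $c_b^\pm$ are not all zero. These coefficients do not depend on $q$ or $t$. We use only the directions $d$ that are basis vectors or sums of two basis vectors of the same factor. Thus finitely many covers occur, and the bounds on $\alpha$ follow. Using \eqref{eq:noise} with weight one consumes a bounded weight of double layers, and weight $k$ is available for each triple.

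\smallskip\emph{Step 3: second differences.}
We claim that $\pm(\delta_{q+td}-2\delta_q+\delta_{q-td})$ is a positive combination of the measures \eqref{eq:noise}, of bounded total weight and supported within $O(t)$ of $q$. Rescale so that the $c_b^\pm$ are coprime integers for each sign. Write $\tau$ for translation by $td$, and put
\[
\Delta=\tau-2+\tau^{-1},\qquad P^\pm(\tau)=\sum_b n_b^\pm\bigl(\tau^{c_b^\pm}-2+\tau^{-c_b^\pm}\bigr).
\]
The cone generated by \eqref{eq:noise} contains the monomial multiples of $P^+(\tau^j)$ and of $-P^-(\tau^j)$ for all $j\ge1$. The quotients $Q_j^\pm=P^\pm(\tau^j)/\Delta$ are sums of Fej\'er kernels, so they are nonzero Laurent polynomials with nonnegative coefficients. The identity $Q_1^-P^+(\tau^j)-Q_j^+P^-(\tau)=0$ shows that the cone also contains $-P^+(\tau^j)$. So it contains the ideal generated by the $P^+(\tau^j)$.

Suppose that $\zeta\ne0$ is a common zero of the $Q_j^+$. All powers of $\zeta$ are roots of $P^+$, so $\zeta$ is a root of unity. Then $P^+(\zeta)=0$ forces $\zeta^{c_b^+}=1$ for all $b$, so $\zeta=1$. But $Q_j^+(1)>0$. Hence the $Q_j^+$ generate the unit ideal, and the cone contains $\pm\Delta$. This identity is independent of $q$ and $t$, which proves the claim.

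\smallskip\emph{Step 4: general measures.}
Cover $\Gamma$ by finitely many small open cubes with rational corners and connected union. Let $\cU$ be an invariant neighborhood of $\Gamma$ inside this union. Second differences are preserved by rescaling $y$, so we may assume that the $y$-support of $\mu$ lies in the unit cube.

For rational $p\in[0,1]$, the measure $\delta_p-(1-p)\delta_0-p\delta_1$ is a combination of second differences of total weight at most one. To see this, split $\delta_p$ evenly between the nearer endpoint and the reflection of that endpoint in $p$, and iterate. Only finitely many points occur, and the weights are sums of geometric series. Doing this in each coordinate moves $\mu$ to the corners of the cubes, using total weight $O(|\mu|)$. The new measure still has vanishing moments, has variation at most $|\mu|$, and lies in a fixed finite-dimensional space.

It remains to see that each measure in this space is a combination of the available second differences, since the bound on the weight then follows by linearity. Consider a function that all of them annihilate. It is locally affine in each coordinate. The diagonal directions eliminate products of two coordinates from the same factor. By connectedness, the function is a linear combination of the components of $1$, $z$, $y$ and $z\otimes y$. The assertion follows by duality. Averaging over $\pi_1W$ proves (ii).
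\end{proof}

Taking $y=0$ and then forgetting $y$, we obtain the following special case. If labels are read without $y$, every invariant rational measure on $\cU$ with zero mass and zero mean is the boundary of a collection.

\section{Proofs of the main results}\label{sec:proofs}

The \emph{negative} of a piece is obtained by changing the signs of $\psi$ and $\alpha$ and choosing a new primitive. This is possible for walls. Indeed, they lift to $M_\infty$, so $\omega$ is exact on them.

\subsection{Proof of Theorem~\ref{thm:null}}
By (V1), we may assume that $b_1(M)\ge3$, that $\pi_1M$ embeds in a right-angled Artin group, and that $M$ contains a nonseparating acylindrical surface.

Suppose that the dual Thurston ball has $2m$ vertices, so that the Thurston norm has $2m$ top-dimensional cones. The kernels of the vertices are $m$ distinct hyperplanes, three of which are independent. They cut $H^1(M;\R)$ into at least $8+2(m-3)>2m$ regions. So some vertex changes sign on some top-dimensional cone. By (V2), a finite cover has a fibered class $v$ whose Euler class changes sign on a fibered cone, and therefore vanishes on a fiber. By Proposition~\ref{prop:fiber}(i), we may pass to a further cover and assume that we are in the setting of Section~\ref{sec:walls}, with $w=0$ and two states $\pm(v,\phi)$. In this proof we read labels without $y$.

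Take finitely many walls from the state $+$ to the state $-$ whose classes $x$ have fluxes that positively span the image of $\Phi$. Choose positive rational weights for which these fluxes sum to zero, and add the negatives of the walls with the same weights. Choose $\cZ$ to contain all boundary germs of the forms $a$ and $x$. Then choose $\delta$ so small that the germs of $\alpha=a+\delta x$ lie in the sets $\pm\cU$ of Proposition~\ref{prop:moments}.

By (S1), the boundary has mass zero in each state, and $\bar z_+\in\ker\Phi$. So $-\bar z_+$ is the difference of the boundary germs of a closed form $\eta$ on $A$, and we may take these germs in $\cZ$. Add the piece $(A,\phi,v+\eta/l)$ and its negative, with a large weight $l$. Now the means vanish as well. Proposition~\ref{prop:moments} completes this to a collection with $\partial=0$ that is symmetric under negation.

Say that two labels are \emph{linked} if they are joined by a chain of connected pieces of the collection in which consecutive pieces share a label. For any short progression $z-d,z,z+d$ in $\cU$, we may add collections with boundaries $\pm\mu$, where $\mu$ is the $\pi_1W$-average of its second difference, together with their negatives. Each class of linked pieces has boundary of mass zero, so this links the three labels. In this way we link one left label of a wall to $v$ and one right label to $-v$. The class of this wall is then symmetric under negation and has $\partial=0$. Discard the other classes and apply Lemma~\ref{lem:glue}.

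If two components of the resulting cover share a label, cut both along the corresponding copies of $W_*$ and reglue crosswise. Elevations of $W$ are nonseparating, so this merges the two components. We thus obtain a connected cover with a nonsingular closed form $\alpha$. By symmetry, $\int\alpha\wedge\rho=0$ for every closed $2$-form $\rho$ on $M$. These are rational linear conditions on $[\alpha]$. A nearby rational form that satisfies them defines the required fibration.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
\emph{Choice of states.}
If $b_1(M)=0$ then $w=0$, and we pass to a cover with $b_1>0$. Since $w$ is interior to the dual ball, it is a convex combination of all the vertices with positive coefficients. Consider the cover given by (V2) and the fibered cones that it provides, together with their deck translates and their negatives. The average of the Euler classes over a deck orbit is the pull-back of a vertex, and every vertex occurs. So we have rational fibered classes $v_i$, symmetric under negation, with
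\[
\sum_i\theta_i(e_i-w)=0\qquad\text{for some }\theta_i>0.
\]
Hence the cone generated by the classes $e_i-w$ is a linear subspace $E$. It contains $w$, because $(e_i-w)+(-e_i-w)=-2w$.

By Theorem~\ref{thm:null}, a further cover has a fiber on which $w$ and all the $e_i$ vanish. By (V1) and Proposition~\ref{prop:fiber}(i), we may therefore assume that we are in the setting of Section~\ref{sec:walls}, with states $(v_i,\phi_i)$ symmetric under negation.

Take a wall for each ordered pair of distinct states, weighted as in (S1), together with its negative. Add one plain copy of $A$ in each state. The boundary has mass zero in each state. Choose $\cZ$ to contain all boundary germs of the forms $a$, $x$ and $\beta-b_i$, and those of the extensions given by Proposition~\ref{prop:wall}(d) for a basis of $H^1(A_n;\Q)$. Apply Proposition~\ref{prop:moments} in each state, and fix $\delta$ so that the germs of $a+\delta x$ lie in the resulting neighborhoods $\cU_i$. Fix a rational $\lambda>1$ close to $1$, and add the collections $\mathcal H_k$ for all states. We now make the moments vanish, keeping the total variation bounded independently of $k$.

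\smallskip\emph{The moments $\bar y_i$.}
By (S2), a wall and its negative together contribute a multiple of $w$ to $\sum\Phi(\bar y_i)$. Every other piece contributes a multiple of some $e_i-w$. So the sum lies in $E$, and we can cancel it by adding plain pieces. Taking these to be very long, we may keep their total weight below one.

Next we add closed forms to $\beta$ on the walls. By (S1) and Proposition~\ref{prop:wall}(d), this moves any flux from one state to another, so we can arrange that $\Phi(\bar y_i)=0$ for each $i$. Finally, adding a closed form to $\beta$ on each plain copy of $A$ gives $\bar y_i=0$. All the germs involved may be taken in $\cZ$.

\smallskip\emph{The moments $z$ and $z\otimes y$.}
Here we allow $\alpha$ to be rescaled across a gluing surface. Formally, we admit pieces of thickness zero: covers of $W$ with label $(z,y)$ on one side and $(\lambda z,y)$ on the other. Such a piece contributes the $\pi_1W$-average of $\pm(\delta_{(\lambda z,y)}-\delta_{(z,y)})$. We let $z$ range over a fixed basis of $\cZ$ contained in $\cU_i$. These pieces change neither the mass nor $\bar y_i$. Before averaging, they change the other two moments by $\pm(\lambda-1)z$ and $\pm(\lambda-1)z\otimes y$. The moments to be cancelled are invariant, so the averaging does no harm.

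The means $\bar z_i$ do not depend on $k$. We cancel them using $y=0$. We then cancel the moments $z\otimes y$ using pairs of opposite sign, one with a given $y$ and one with $y=0$. Taking $y$ very large makes the weights of these pairs small.

\smallskip\emph{Gluing.}
The boundary measure now has vanishing moments in each state, and its total variation is bounded independently of $k$. For large $k$, Proposition~\ref{prop:moments}(ii) lets us replace the collections $\mathcal H_k$ so that the total boundary is zero. Glue as in Lemma~\ref{lem:glue}, and let $M'$ be a three-dimensional component of the result.

On $M'$, the field $\psi$ and the form $\beta$ are globally defined, and $d\beta=\Omega_\psi-\omega$. So the Euler class of $\psi^\perp$ is the pull-back of $w$. For $\lambda$ close to $1$, no translate of one of our basis germs is $\lambda$ times another. So the factors in a stack of pieces of thickness zero alternate, and $\alpha$ is multiplied by $1$ or $\lambda^{\pm1}$ across each gluing surface. Hence $\ker\alpha$ defines a smooth, cooriented, transversely affine foliation. It is transverse to the volume-preserving field $\psi$, so it is taut and has the same Euler class.

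It remains to see that $\psi$ is quasigeodesic. There is a constant $K$, independent of $\lambda$ and $k$, with $|\alpha|\le K$, $|\psi|\le K$ and $\alpha(\psi)\ge1/K$ on every piece. A ball of radius $R$ in $\HH$ meets a bounded number of sheets of $W$. If $\lambda$ is close enough to $1$ in terms of $R$, we can therefore rescale $\alpha$ on this ball, by factors in $[1/2,2]$, to an exact form $df$. Then $|df|\le2K$ and $df(\psi)\ge1/(2K)$. So orbit segments of length at most $R$ are quasigeodesics with a constant depending only on $K$. For $R$ large in terms of $K$, the local-to-global principle in $\HH$ shows that all orbits are quasigeodesics.\qed

\subsection{Proof of Corollary~\ref{cor:pA}}
Frankel and Landry \cite{FL} prove that every quasigeodesic flow $\psi$ on a closed hyperbolic 3-manifold can be deformed to a quasigeodesic pseudo-Anosov flow $\psi'$. That is, some map homotopic to the identity takes each orbit of $\psi$ onto an orbit of $\psi'$.

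The orbit spaces $\mathcal O$ and $\mathcal O'$ of the lifted flows are planes \cite{Ca}. A lift of the map is at bounded distance from the identity, so it induces a proper equivariant map $\mathcal O\to\mathcal O'$. Orient $\psi'$ so that the lift has degree one on orbits. It also has degree one on $\HH$, so the map of planes has degree one. The Euler classes of the two flows are those of the flat plane bundles over $M'$ with fibers $\mathcal O$ and $\mathcal O'$. Our map identifies the Thom classes of these bundles, and hence their Euler classes.\qed

\end{document}
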